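\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{quest}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Zcl}{Z^{\mathrm{cl}}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Entropy and rigidity of pseudo-rotations]{Pseudo-rotations can have positive entropy, but only with a Brjuno rotation vector}
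\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It has been conjectured that a Hamiltonian diffeomorphism of $\CP^n$ with only $n+1$ periodic points has zero topological entropy. This was known for $n=1$, and for exponentially Liouville rotation vectors. We disprove the conjecture for every $n\geq2$, by smooth examples of positive metric entropy. We also prove that such a map is $C^\infty$-rigid, and so has zero entropy, whenever its rotation vector violates the Brjuno condition. For the rotation vectors of circle actions the two results match: positive entropy is possible exactly when the Brjuno condition holds. Rigidity comes from shadowing orbits by loops on Floer cylinders of small energy, combined with a determinant estimate. The examples are limits of conjugates of one fixed rotation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of results}
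By a theorem of Katok \cite{Ka}, a smooth diffeomorphism of a closed surface with positive topological entropy has infinitely many periodic points. In higher dimensions one can remove all periodic points by taking a product with an irrational rotation of a torus. This product is never Hamiltonian, which leaves the following question.

\begin{quest}\label{Q:entropy}
Can a Hamiltonian diffeomorphism of a closed symplectic manifold have finitely many periodic points and positive topological (or metric) entropy?
\end{quest}

The topological version is raised by \c{C}ineli \cite{Ci}, who constructs positive entropy maps that have the simplest possible Floer barcodes but infinitely many fixed points. The central case is the following one, singled out by Ginzburg and G\"urel \cite{GG18}. We give $\CP^n$ the Fubini--Study form for which lines have area $1$. Diffeomorphisms and Hamiltonians are $C^\infty$.

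\begin{definition}
A \emph{pseudo-rotation} of $\CP^n$ is a Hamiltonian diffeomorphism $\varphi$ with exactly $n+1$ periodic points. These points are then fixed. If $a_0,\dots,a_n\in\T=\R/\Z$ are their actions, the \emph{rotation vector} of $\varphi$ is
\[
\alpha=(a_1-a_0,\dots,a_n-a_0)\in\T^n .
\]
\end{definition}

The vector depends on the numbering of the fixed points, but not on the generating Hamiltonian. The basic example is
\[
R_\alpha[z_0:\dots:z_n]=[z_0:e^{2\pi i\alpha_1}z_1:\dots:e^{2\pi i\alpha_n}z_n].
\]
It is a pseudo-rotation, with rotation vector $\alpha$, when all $\alpha_i$ and all $\alpha_i-\alpha_j$ with $i\neq j$ are irrational. The method of Anosov and Katok gives ergodic examples \cite{AK,LS}. It has nevertheless been conjectured that every pseudo-rotation of $\CP^n$ has zero topological entropy; see \cite[Section 1]{Ci}, and \cite{CGG} for indirect evidence.

For $n\geq2$ the known cases of this conjecture come from rigidity. A map $\varphi$ is \emph{$C^r$-rigid} if $\varphi^{q_k}\to\id$ in the $C^r$-topology for some sequence $q_k\to\infty$. Let $\|\cdot\|$ be the distance to $0$ in $\T^n$, in the supremum norm. Call $\alpha$ \emph{exponentially Liouville} if for every $c>0$ there is $q\geq1$ with $\|q\alpha\|<e^{-cq}$.

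Bramham \cite{Br} proved that pseudo-rotations of the disk with exponentially Liouville rotation number are $C^0$-rigid. Ginzburg and G\"urel \cite{GG18} extended this to $\CP^n$. (They state the condition in terms of mean indices, which agree with the actions up to scaling and a shift.) Joksimovi\'c and Seyfaddini \cite{JS} treated exponentially Liouville Anosov--Katok maps of other manifolds. On the disk, Avila, Fayad, Le Calvez, Xu and Zhang \cite{AFLXZ} obtained $C^\infty$-rigidity for all non-Brjuno rotation numbers; for regularity below $C^2$ see \cite{LWY,WYu}. The proof in \cite{AFLXZ} uses Brouwer theory and an effective form of Katok's closing lemma, and is specific to dimension two.

We say that $\alpha\in\T^n$ is \emph{Brjuno} if
\begin{equation}\label{E:Brjuno}
\sum_{j\geq0}2^{-j}\log\frac1{\Omega_\alpha(2^j)}<\infty,
\qquad\text{where }\ \Omega_\alpha(m)=\min_{1\leq q\leq m}\|q\alpha\|.
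\end{equation}
For $n=1$ this is equivalent to the usual condition $\sum q_j^{-1}\log q_{j+1}<\infty$ on the continued fraction denominators of an irrational number \cite{Brj}. For an exponentially Liouville vector the terms in \eqref{E:Brjuno} are not even bounded. Our first result extends the rigidity theorem of \cite{AFLXZ} to every dimension.

\begin{theorem}\label{T:rigid}
Every pseudo-rotation of $\CP^n$ whose rotation vector is not Brjuno is $C^\infty$-rigid.
\end{theorem}

Our second result answers question \ref{Q:entropy}. Metric entropy always refers to the normalized symplectic volume.

\begin{theorem}\label{T:entropy}
Let $\T^d$ act effectively and in a Hamiltonian way on a closed connected symplectic manifold $M^{2n}$, where $1\leq d<n$. Let $R$ be the action of an element of $\T^d$ whose first coordinate is Brjuno, and let $V$ be a neighborhood of a free orbit. Then there are Hamiltonian diffeomorphisms $\varphi$ of $M$, of arbitrarily large metric entropy, such that:
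\begin{itemize}
\item $\varphi$ has the same periodic points as $R$;
\item $\varphi\circ R^{-1}$ is generated by a Hamiltonian with compact support in $V$;
\item $\varphi$ is a $C^\infty$-limit of Hamiltonian conjugates of $R$.
\end{itemize}
\end{theorem}

For example, $\CP^2$ carries a Hamiltonian diffeomorphism with three periodic points and positive metric entropy. Together the two theorems give a sharp dichotomy.

\begin{corollary}\label{C:sharp}
Let $n\geq2$, let $w\in\Z^n$ have distinct non-zero entries with greatest common divisor $1$, and let $a\in\T$ be irrational. The following are equivalent.
\begin{enumerate}
\item $a$ is not Brjuno.
\item Every pseudo-rotation of $\CP^n$ with rotation vector $aw$ is $C^\infty$-rigid.
\item Every such pseudo-rotation is $C^0$-rigid.
\item Every such pseudo-rotation has zero topological entropy.
\item Every such pseudo-rotation has zero metric entropy.
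\end{enumerate}
\end{corollary}

\begin{proof}[Proof of corollary \ref{C:sharp}]
Since $\Omega_{aw}\leq\max_i|w_i|\cdot\Omega_a$, theorem \ref{T:rigid} gives $(1)\Rightarrow(2)$, and $(2)\Rightarrow(3)$ is trivial. If $\varphi^{q_k}\to\id$ uniformly, then for every invariant probability measure $\mu$ and every finite Borel partition $\xi$ we have $h_\mu(\varphi,\xi)\leq H_\mu(\xi\,|\,\varphi^{-q_k}\xi)\to0$. The variational principle now gives $(3)\Rightarrow(4)\Rightarrow(5)$.

If $a$ is Brjuno, apply theorem \ref{T:entropy} to the circle action $t\mapsto R_{tw}$ and to $R=R_{aw}$, with $V$ containing no fixed point. The resulting map has the same $n+1$ periodic points as $R_{aw}$, with the same actions. So (5) fails.
\end{proof}

\begin{remark}
These examples coincide with $R_{aw}$ near the fixed points, so all their iterates are non-degenerate. More generally, let $T\subset\T^n$ be a proper subtorus acting on $\CP^n$ with isolated fixed points. Almost every number is Brjuno, so by theorem \ref{T:entropy} almost every $\alpha\in T$ is the rotation vector of a pseudo-rotation with positive metric entropy.
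\end{remark}

The construction needs a symplectic plane on which $R$ acts trivially, and this is the reason for the hypothesis $d<n$. We do not know the answer to the following.

\begin{quest}
Let $n\geq2$. Can a pseudo-rotation of $\CP^n$ have positive entropy if $1,\alpha_1,\dots,\alpha_n$ are rationally independent?
\end{quest}

\subsection{Using Floer cylinders to shadow an orbit}
Suppose that $\|q\alpha\|$ is small. The method of \cite{Br,GG18} finds a Floer cylinder of period $q$ and small energy through each point. A loop on this cylinder gives a closed pseudo-orbit with errors of order $\|q\alpha\|^{1/4}$. Comparing it with the true orbit by Gronwall's inequality costs a factor $e^{Cq}$, which explains the exponentially Liouville hypothesis.

We replace the condition of passing through a point by a homologous condition that involves the whole loop. The cost is then governed by the least singular value of the operator
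\[
L:(v_j)\mapsto(v_j-D\varphi\,v_{j-1})
\]
along the orbit. Let $\sigma$ be a small power of $\|q\alpha\|$. If the singular value is at least $\sigma$, we show that the derivatives along the orbit are $O(1/\sigma)$. If it is less than $\sigma$, a regularized determinant of $LL^*$ loses a factor $\sigma$. The logarithm of this determinant is non-negative and subadditive. So its losses per unit time, of size $q^{-1}\log(1/\sigma)$, must be summable over the scales $q$. Their sum is a Brjuno series.

That spaces of Floer trajectories carry the cohomology of the manifold is an idea of Floer \cite{Fl} and Hofer \cite{Ho}. Tracing a true orbit by a member of a continuous family of pseudo-orbits is known as inverse shadowing \cite{Pi}. Controlling small eigenvalues by a lower bound on a determinant is the mechanism behind the log-H\"older estimate of Craig and Simon \cite{CS}.

\subsection{Using cancellation to hide hyperbolicity}
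For theorem \ref{T:entropy} we work near a free orbit, where $R$ is the product of a rotation with the identity of a disk. After a conjugation, orbits apply to the disk a strongly expanding map $P$, later $P^{-1}$, later $P$ again, and so on. By inserting tiny perturbations we turn a stretch of this sequence into
\[
P'=\cdots P^{-1}\psi_3P\psi_2P^{-1}\psi_1P .
\]
The next stretch is turned into $(P')^{-1}$ by inserting the inverse perturbations in reverse order. The new map is again conjugate to $R$, and we can repeat with $P'$. An insertion of size $\epsilon$ prevents the cancellation of $P$ with $P^{-1}$, up to a loss $O(\log(1/\epsilon))$ in the logarithm of the derivative. The sum of these losses per unit time is again a Brjuno series.

Taking limits of conjugates is the idea of \cite{AK}, although here the rotation is never changed. For quasi-periodic $\mathrm{SL}(2,\R)$ cocycles, Young \cite{Yo} maintained a positive exponent inductively under the Brjuno condition, and Wang and You \cite{WYou} used smooth perturbations to create cancellations. We choose the $\psi_i$ by averaging over rotations and translations, in the spirit of \cite{AB,BXY}.

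\section{Preliminaries}\label{S:prelim}
Until section \ref{S:entropy}, $M=\CP^n$, with its standard complex structure $J$ and the metric $\omega(\cdot,J\cdot)$. We fix a pseudo-rotation $\varphi$ with rotation vector $\alpha$, and a Hamiltonian $H\in C^\infty(\R/\Z\times M)$ generating it, with the convention $\omega(X_H,\cdot)=-dH$. The letter $C$ denotes constants that depend on $H$, but never on the period $q$.

Let $H'$ be a Hamiltonian of period $q$. Its Floer homology over $\mathbb F_2$, built from capped $q$-periodic orbits, is one-dimensional in each degree $2j-n$, $j\in\Z$. Let $c_j(H')$ be the spectral invariant of the generator. For non-degenerate $H'$ this is the least action level at which the generator is represented by a cycle. We use the following facts; see \cite{GG09} and \cite[Sections 2 and 3]{GG18}.
\begin{itemize}
\item $c_j(H')$ lies in the action spectrum and is $C^0$-continuous in $H'$.
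\item $c_{j+n+1}(H')=c_j(H')+1$.
\item $c_j(H')<c_{j+1}(H')$ if there are only finitely many $q$-periodic orbits.
\end{itemize}
Write $H^{(q)}$ for $H$ regarded as $q$-periodic, and set
\[
\delta(q)=\min_j\big(c_{j+n}(H^{(q)})-c_j(H^{(q)})\big).
\]
The next lemma is a form of the spectral norm estimate of \cite{GG18}.

\begin{lemma}\label{L:gap}
$0<\delta(q)\leq2\|q\alpha\|$ for all $q\geq1$.
\end{lemma}
\begin{proof}
The spectrum of $H^{(q)}$ is the union of the $n+1$ classes $qa_i+\Z$. As $c_0<\dots<c_n<c_0+1$, these classes are distinct and the $c_j$ list the spectrum in increasing order. The closed interval of radius $\|q\alpha\|$ about a lift of $qa_0$ meets every class, so it contains $n+1$ consecutive $c_j$.
\end{proof}

For $q\geq1$ and $\epsilon>0$ define the compact sets of pseudo-orbits and of closed pseudo-orbits,
\begin{align*}
Z&=\{(y_0,\dots,y_q)\in M^{q+1}:\dist(y_j,\varphi(y_{j-1}))\leq\epsilon\text{ for }1\leq j\leq q\},\\
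\Zcl&=\{y\in Z:y_q=y_0\}.
\end{align*}
The true orbits form a manifold $\Orb\subset Z$ diffeomorphic to $M$. All that we need from Floer's equation is the following statement, proved in section \ref{S:Floer}.

\begin{theorem}\label{T:filling}
There are $c,\epsilon_0>0$, independent of $q$, with the following property. Suppose that $\epsilon\leq\epsilon_0$ and $\delta(q)\leq c\epsilon^4$. If $G:Z\to S^{2n}$ is continuous and $G|_{\Orb}$ has degree $\pm1$, then $G(\Zcl)=S^{2n}$.
\end{theorem}

For instance, let $\nu:M\to S^{2n}$ collapse the complement of an open ball. Taking $G(y)=\nu(y_0)$ shows that every point of $M$ is the initial point of an element of $\Zcl$. This case corresponds to the filling property in \cite{Br}.

We also need two arithmetic lemmas, one for each main theorem. They are proved in appendix \ref{S:arith}.

\begin{lemma}\label{L:nonBrjuno}
Suppose that $\alpha\in\T^n$ has infinite order and is not Brjuno. Then there are integers $q_k\to\infty$ such that the numbers $b_k=\log(1/\|q_k\alpha\|)$ satisfy
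\[
b_k\geq\sqrt{q_k},\qquad b_{k+1}\geq3b_k,\qquad\sum_k\frac{q_k}{q_{k+1}}<\infty,\qquad\sum_k\frac{b_k}{q_k}=\infty .
\]
\end{lemma}

Call a continued fraction denominator $Q$ of an irrational number a \emph{jump} if the next denominator is at least $Q^2$.

\begin{lemma}\label{L:Brjuno}
Let $a\in\T$ be Brjuno. There are denominators $Q_0<Q_1<\cdots$ of $a$, with $Q_0$ as large as we wish, such that $Q_{k+1}\geq Q_k^2$ and
\[
\sum_{k\geq1}\bar\rho_{k-1}\log Q_k<\infty,\qquad\text{where }\
\bar\rho_k=\begin{cases}Q_k^{-1}&\text{if $Q_k$ is a jump,}\\ Q_k^{-1/2}&\text{otherwise.}\end{cases}
\]
\end{lemma}

\section{Proof of $C^\infty$-rigidity}\label{S:rigid}

\subsection{A subadditive determinant}
For $x\in M$ put $x_j=\varphi^j(x)$ and $A_j=D\varphi(x_j)$. Define
\[
L=L_q(x):\bigoplus_{j=0}^qT_{x_j}M\to\bigoplus_{j=1}^qT_{x_j}M,\qquad(Lv)_j=v_j-A_{j-1}v_{j-1}.
\]
Both sums are orthogonal, and $|\cdot|$ denotes the resulting norms. The kernel of $L$ consists of the sequences $v_j=D\varphi^j(x)v_0$. It is the tangent space of $\Orb$ at $(x_0,\dots,x_q)$.

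Let $S$ be the restriction of $L$ to $\{v_0=0\}$. It is block triangular, with identity blocks on the diagonal. If $Bv_0=(D\varphi^j(x)v_0)_{j=1}^q$, then $L=S\,(-B\;\;I)$. Since $\det(I+BB^*)=\det(I+B^*B)$, we obtain
\begin{equation}\label{E:Gram}
\det LL^*=\det\sum_{j=0}^qD\varphi^j(x)^*D\varphi^j(x)\geq\max_{0\leq j\leq q}\|D\varphi^j(x)\|^2\geq1 .
\end{equation}
The first inequality holds because every eigenvalue of the sum is at least $1$.

For $0\leq\eta\leq1$ define
\[
\Phi(q,\eta)=\max_{x\in M}\,\log\det\big(L_q(x)L_q(x)^*+\eta I\big).
\]
This is increasing in $\eta$, and $0\leq\Phi(q,\eta)\leq Cq$. Split the indices $1,\dots,p+q$ into the first $p$ and the last $q$. The two diagonal blocks of $L_{p+q}(x)L_{p+q}(x)^*$ are then $L_p(x)L_p(x)^*$ and $L_q(x_p)L_q(x_p)^*$. By Fischer's inequality, the determinant of a positive definite matrix is at most the product of the determinants of its diagonal blocks. So $\Phi$ is subadditive in $q$, and division with remainder gives
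\begin{equation}\label{E:subadd}
\frac{\Phi(q',\eta)}{q'}\leq\frac{\Phi(q,\eta)}{q}+C\frac q{q'}\qquad\text{for all }q,q'\geq1.
\end{equation}

\subsection{The alternative at one scale}

\begin{proposition}\label{P:alternative}
There is $\sigma_0>0$ such that, if $0<\sigma\leq\sigma_0$, $q\leq1/\sigma$ and $\delta(q)\leq\sigma^{29}$, then
\[
\Phi(q,\sigma^3)\leq\max\Big\{\Phi(q,\sigma)-\log\frac1\sigma,\ \ 5n\log\frac1\sigma\Big\}.
\]
\end{proposition}

\begin{proof}
Fix $x$ and write $L=L_q(x)$. If $LL^*$ has an eigenvalue $\lambda<\sigma^2$, then $(\lambda+\sigma^3)/(\lambda+\sigma)\leq\sigma$, and so
\[
\log\det(LL^*+\sigma^3I)\leq\Phi(q,\sigma)-\log(1/\sigma).
\]
Assume from now on that $LL^*\geq\sigma^2I$. Then
\begin{equation}\label{E:sing}
|L^*u|\geq\sigma|u|\ \text{ for all }u,\qquad|Lw|\geq\sigma|w|\ \text{ for all }w\perp\ker L .
\end{equation}
Set $\epsilon=\sigma^7$. Theorem \ref{T:filling} applies if $\sigma_0$ is small.

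\textbf{Step 1: closed pseudo-orbits near the orbit.}
For $v\in\ker L$ and $w\perp\ker L$, let $y(v,w)\in M^{q+1}$ have components $\exp_{x_j}(v_j+w_j)$. Then $(v,w)$ are coordinates on the closed neighborhood
\[
N=\{y(v,w):|v|\leq2\sigma^3,\ |w|\leq\sigma^3\}
\]
of the orbit. If $y(v,w)\in N\cap Z$, Taylor's formula gives $|(L(v+w))_j|\leq C(|v_{j-1}+w_{j-1}|^2+\epsilon)$ for each $j$. Hence
\begin{equation}\label{E:Taylor}
\sigma|w|\leq|Lw|\leq C\big(|v+w|^2+\sqrt q\,\epsilon\big)\leq C\sigma^6 .
\end{equation}
In particular $Z$ does not meet the face $|w|=\sigma^3$ of $N$.

Identify $S^{2n}$ with the ball $\{v\in\ker L:|v|\leq2\sigma^3\}$ modulo its boundary. Let $G(y(v,w))=v$ on $N\cap Z$, and let $G$ send the rest of $Z$ to the collapsed boundary. By the preceding observation, $G$ is continuous.

For points of $\Orb$ the term $\sqrt q\,\epsilon$ is absent from \eqref{E:Taylor}. So a point $y(0,w)\in N\cap\Orb$ satisfies $\sigma|w|\leq C|w|^2\leq C\sigma^3|w|$, which forces $w=0$. Thus $0$ has exactly one preimage under $G|_\Orb$. The derivative there is the identity of $\ker L$, so $G|_\Orb$ has degree $\pm1$. By theorem \ref{T:filling} and \eqref{E:Taylor}, for each $v\in\ker L$ with $|v|\leq\sigma^3$ there is $w$ with
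\[
y(v,w)\in\Zcl,\qquad|w|\leq C\sigma^5 .
\]
The choice $v=0$ gives $\dist(x_0,x_q)\leq C\sigma^5$. For $|v|=\sigma^3$, the triangle inequality and $y_q=y_0$ give $|v_q+w_q|\leq|v_0+w_0|+\dist(x_0,x_q)$. By homogeneity we conclude that
\begin{equation}\label{E:ends}
|v_q|\leq|v_0|+C\sigma^2|v|\qquad\text{for all }v\in\ker L .
\end{equation}

\textbf{Step 2: symplectic duality.}
The adjoint is $(L^*u)_j=u_j-A_j^*u_{j+1}$, with $u_0=u_{q+1}=0$. Since $\varphi$ is symplectic, $A_j^*JA_j=J$. Given $v\in\ker L$, put $u_j=Jv_j$ for $1\leq j\leq q$. Then
\[
L^*u=(-Jv_0,0,\dots,0,Jv_q),
\]
so $\sigma|u|\leq|v_0|+|v_q|$ by \eqref{E:sing}. Using $|v|\leq|v_0|+|u|$ and \eqref{E:ends}, we find $\sigma|v|\leq3|v_0|+C\sigma^2|v|$. For small $\sigma_0$ this gives $|v|\leq6|v_0|/\sigma$.

In other words, the eigenvalues of the sum in \eqref{E:Gram} are at most $(6/\sigma)^2$. Hence $\det LL^*\leq(6/\sigma)^{4n}$. Adding $\sigma^3I$ multiplies each of the $2nq$ eigenvalues of $LL^*$ by at most $1+\sigma$. Therefore
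\[
\log\det(LL^*+\sigma^3I)\leq4n\log(6/\sigma)+2nq\sigma\leq5n\log(1/\sigma).\qedhere
\]
\end{proof}

\subsection{Summing over the scales}

\begin{proof}[Proof of theorem \ref{T:rigid}]
By lemma \ref{L:gap}, $\alpha$ has infinite order. Take $q_k$ and $b_k$ from lemma \ref{L:nonBrjuno}, so that $\delta(q_k)\leq2e^{-b_k}$. Put
\[
\Gamma_k=\max_{0\leq j\leq q_k}\ \max_{x\in M}\|D\varphi^j(x)\|.
\]

\textbf{Step 1: first derivatives.}
Fix $0<\kappa\leq1/30$ and let $\sigma_k=e^{-\kappa b_k}$. For large $k$, proposition \ref{P:alternative} applies to $q_k$ and $\sigma_k$. We claim that
\begin{equation}\label{E:often}
\Phi(q_k,\sigma_k^3)\leq5n\kappa b_k\qquad\text{for infinitely many }k.
\end{equation}
Suppose not, and put $f_k=\Phi(q_k,\sigma_k^3)/q_k\geq0$. Since $\sigma_{k+1}\leq\sigma_k^3$, the proposition and \eqref{E:subadd} give, for all large $k$,
\[
f_{k+1}\leq\frac{\Phi(q_{k+1},\sigma_k^3)-\kappa b_{k+1}}{q_{k+1}}
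\leq f_k+C\frac{q_k}{q_{k+1}}-\kappa\frac{b_{k+1}}{q_{k+1}}.
\]
Summing yields $f_k\to-\infty$, a contradiction.

By \eqref{E:Gram} and \eqref{E:often}, $2\log\Gamma_k\leq5n\kappa b_k$ infinitely often. As $\kappa$ is arbitrarily small and $q_k\leq b_k^2$, we may pass to a subsequence along which
\[
q_k\Gamma_k=e^{o(b_k)}.
\]

\textbf{Step 2: uniform convergence.}
Apply theorem \ref{T:filling} with $q=q_k$ and $\epsilon=(2e^{-b_k}/c)^{1/4}$. For each $x\in M$ there is $y\in\Zcl$ with $y_0=y_q=x$. Hence
\begin{align*}
\dist(\varphi^{q}(x),x)&\leq\sum_{j=1}^{q}\dist\big(\varphi^{q-j}(\varphi(y_{j-1})),\varphi^{q-j}(y_j)\big)\\
&\leq q_k\Gamma_k\epsilon=e^{-b_k/4+o(b_k)}.
\end{align*}

\textbf{Step 3: higher derivatives.}
Use normal coordinates at the points $x_j$ of an orbit. For $r\geq2$ the chain rule reads $D^r\varphi^{j+1}(x)=A_jD^r\varphi^j(x)+E_j$. Here $E_j$ is a polynomial of degree at most $r$, with bounded coefficients, in the derivatives of $\varphi^j$ at $x$ of order less than $r$. Thus
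\[
D^r\varphi^j(x)=\sum_{i<j}D\varphi^{j-1-i}(x_{i+1})E_i ,
\]
which has norm at most $q_k\Gamma_k\max_{i<j}|E_i|$ when $j\leq q_k$. By induction on $r$, we get $\max_{j\leq q_k}\|\varphi^j\|_{C^r}=e^{o(b_k)}$ for every fixed $r$.

Embed $M$ in a Euclidean space, and apply the interpolation inequality $\|f\|_{C^r}^2\leq C_r\|f\|_{C^0}\|f\|_{C^{2r}}$ to $f=\varphi^{q_k}-\id$. With step 2 this gives $\|\varphi^{q_k}-\id\|_{C^r}\leq e^{-b_k/8+o(b_k)}\to0$.
\end{proof}

\section{Proof of theorem \ref{T:filling}}\label{S:Floer}
We use the standard transversality, compactness and gluing theory for Floer's equation on a monotone manifold \cite{Fl,MS}. Call a $q$-periodic pair $(H',J')$ \emph{regular} if $H'$ is non-degenerate, $J'$ is $\omega$-compatible, and the spaces of finite energy solutions $u:\R\times\R/q\Z\to M$ of
\begin{equation}\label{E:Floer}
\partial_su+J'_t(u)\big(\partial_tu-X_{H'_t}(u)\big)=0
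\end{equation}
are cut out transversally. Regular pairs are dense. We may therefore fix a family of regular pairs which is bounded in every $C^r$-norm and contains, for each $q$, a sequence of $q$-periodic pairs converging to $(H,J)$. All pairs below are taken from this family. The energy $E(u)=\iint\omega(\partial_su,J'\partial_su)\,ds\,dt$ equals the drop in action along $u$.

\subsection{From cylinders to pseudo-orbits}
The following estimate is the one used in \cite{Br,GG18}.

\begin{lemma}\label{L:small}
If $u$ solves \eqref{E:Floer} and $E(u)\leq1/2$, then $\sup|\partial_su|\leq CE(u)^{1/4}$.
\end{lemma}
\begin{proof}
The gradients of all such solutions, for all $q$, are uniformly bounded. Otherwise, lifting to the plane and rescaling would give a non-constant holomorphic sphere of area at most $1/2$, whereas areas of spheres are integers. Interior elliptic estimates then give a constant $b$, independent of $q$, that bounds both $|\partial_su|$ and its Lipschitz constant. If $|\partial_su|=m$ at a point, then $|\partial_su|\geq m/2$ on the open disk of radius $m/(2b)\leq1/2$ about it. This disk embeds in the cylinder, so $m^4\leq CE(u)$.
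\end{proof}

Put
\[
\ev(u)=\big(u(0,0),u(0,1),\dots,u(0,q)\big)\in M^{q+1}.
\]
If $E(u)\leq1/2$, then lemma \ref{L:small} and Gronwall's inequality, applied over a time interval of length one, give
\[
\dist\big(u(0,j),\varphi(u(0,j-1))\big)\leq C\big(E(u)^{1/4}+\|X_{H'}-X_H\|_{C^0}\big).
\]
Choose $\epsilon_0\leq1$ below the injectivity radius of $M$, and then choose $c$ small. For $\epsilon\leq\epsilon_0$ and $H'$ sufficiently close to $H$ we obtain
\begin{equation}\label{E:implication}
E(u)\leq2c\epsilon^4\quad\Longrightarrow\quad\ev(u)\in\Zcl .
\end{equation}

\subsection{Deforming the constraint}
Let $G$ be as in theorem \ref{T:filling}, and suppose that $G(\Zcl)\neq S^{2n}$. Choose a smooth map $\nu:M\to S^{2n}$ that sends an open ball diffeomorphically onto $S^{2n}\setminus\{\infty\}$ and the rest of $M$ to $\infty$. We choose it with the same degree as $G|_\Orb$, where $\Orb$ is identified with $M$ by $\pr_0(y)=y_0$.

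Forgetting $y_q,y_{q-1},\dots,y_1$ in turn exhibits $Z$ as an iterated bundle of closed balls over $M$. So $\pr_0:Z\to M$ is a homotopy equivalence, with the section $\Orb$ as a homotopy inverse. By Hopf's degree theorem, $G$ is homotopic on $Z$ to $G_0=\nu\circ\pr_0$.

The map $G_0$ is defined on all of $M^{q+1}$. By Borsuk's homotopy extension theorem and smooth approximation, there is a smooth homotopy
\[
G_\lambda:M^{q+1}\to S^{2n},\qquad0\leq\lambda\leq1,
\]
with $G_1|_Z$ so close to $G$ that the compact set $G_1(\Zcl)$ is still not the whole sphere.

\subsection{Counting cylinders}
Choose $j$ realizing the minimum in $\delta(q)$. Take a regular pair so close to $(H,J)$ that \eqref{E:implication} holds and
\begin{equation}\label{E:close}
c_{j+n}(H')-c_j(H')<2c\epsilon^4 .
\end{equation}
For capped orbits $\bar x,\bar y$, let $\M(\bar x,\bar y)$ be the manifold of solutions of \eqref{E:Floer} from $\bar x$ to $\bar y$, not divided by translation in $s$. Its dimension is the index difference. By Sard's theorem we can choose $p\notin G_1(\Zcl)\cup\{\infty\}$ which is a regular value of all the maps
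\[
[0,1]\times\M(\bar x,\bar y)\to S^{2n},\qquad(\lambda,u)\mapsto G_\lambda(\ev(u)),
\]
and of their restrictions to $\lambda=0$ and $\lambda=1$.

For $\lambda=0,1$ define an operator $\Theta_\lambda$ of degree $-2n$ on the Floer complex by counting, modulo $2$, the solutions of index $2n$ with $G_\lambda(\ev(u))=p$. Define $\Upsilon$ by counting the pairs $(\lambda,u)$ that satisfy the same equation with $u$ of index $2n-1$.

Only spaces of index at most $2n+1$ are needed to analyze these operators. A sphere bubble uses up index at least $2(n+1)$, and cylinders have non-negative index, so these spaces are compact up to breaking. All the points at which we evaluate lie on the circle $s=0$, so in a broken limit the constraint is carried by a single cylinder. By the choice of $p$, that cylinder has index at least $2n$ if $\lambda\in\{0,1\}$, and at least $2n-1$ in general. Every other cylinder in the limit has index at least $1$.

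The counts are therefore finite, and the ends of the one-dimensional constrained spaces are the once-broken configurations whose unconstrained piece has index $1$. Counting these ends, together with the boundary points at $\lambda=0,1$, gives
\[
\partial\Theta_\lambda=\Theta_\lambda\partial,\qquad\Theta_0+\Theta_1=\partial\Upsilon+\Upsilon\partial .
\]

The constraint defining $\Theta_0$ is $u(0,0)=\nu^{-1}(p)$. So $\Theta_0$ induces quantum multiplication by the class of a point \cite{Fl,PSS}. This class is invertible in the quantum homology of $\CP^n$. Hence $\Theta_1$ sends the generator in degree $2(j+n)-n$ to the generator in degree $2j-n$.

On the other hand, a cylinder counted by $\Theta_1$ has $\ev(u)\notin\Zcl$, so $E(u)>2c\epsilon^4$ by \eqref{E:implication}. Applying $\Theta_1$ to a cycle realizing $c_{j+n}(H')$, we find $c_j(H')\leq c_{j+n}(H')-2c\epsilon^4$. This contradicts \eqref{E:close} and proves theorem \ref{T:filling}. \qed

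\section{Proof of theorem \ref{T:entropy}}\label{S:entropy}
This section uses no Floer theory. Now $M$, $R$ and $V$ are as in theorem \ref{T:entropy}.

\subsection{The local model}
By the equivariant normal form theorem \cite{GS}, a neighborhood of a free orbit is equivariantly symplectomorphic to a neighborhood of $\T^d\times\{0\}$ in $T^*\T^d\times\R^{2(n-d)}$, where the torus acts by translation on $\T^d$. We split off the last symplectic plane. Multiplying $\omega$ by a large constant, which does not affect the theorem, we may assume that $V$ contains the closure of
\[
U=\T^d\times\B\times\D ,
\]
where $\B\subset\R^{2n-d-2}$ and $\D\subset\C$ are open unit balls. Write $y$ for the coordinate in $\B$, $z$ for the coordinate in $\D$, and $\theta$ for the first coordinate of $\T^d$. The map $R$ preserves $y$ and $z$, and adds a Brjuno number $a$ to $\theta$.

For $k\geq0$ let $r_k=\frac12+2^{-k-2}$ and $\D_k=\{|z|<1-r_k\}$. For $E\subset\T$ put
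\[
[E]_k=\{\theta\in E,\ |y|\leq r_k\}\subset U .
\]
If $P$ is a compactly supported area preserving diffeomorphism of $\D$, we write $\widehat P=\id\times\id\times P$. This symplectomorphism of $U$ commutes with $R$ and preserves every set $[E]_k$. We measure the expansion of $P$ by
\[
\Lambda(P)=\int_\D\log\|DP(z)\|\,dz\geq0 .
\]
The next lemma is proved in appendix \ref{S:average}. In it and below, $C_s$ denotes constants that depend only on $s$ and $n$.

\begin{lemma}\label{L:average}
There is an absolute constant $C_*$ with the following property. Let $k,m\geq1$ and $0<\epsilon\leq4^{-k}/C_*$. Let $P$ be an area preserving diffeomorphism with compact support in $\D_{k-1}$. Then there are $K_1,\dots,K_{m-1}\in C_c^\infty(\D_k)$, with $\|K_i\|_{C^s}\leq C_s2^{ks}\epsilon$ for all $s$, whose Hamiltonian time-one maps $\psi_i$ satisfy
\[
\Lambda\big(P^{(-1)^{m-1}}\psi_{m-1}\cdots P\psi_2P^{-1}\psi_1P\big)\geq m\Big(\Lambda(P)-C_*\log\frac1\epsilon\Big).
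\]
\end{lemma}

It is essential that the loss does not depend on $P$.

Take the sequence $Q_k$ of lemma \ref{L:Brjuno} with $Q_0\geq\max\{208^4,C_*\}$. Then $Q_k\geq4^kQ_0$. Choose integers $N_k\geq1$ tending to infinity so slowly that
\[
\Sigma=\sum_{k\geq1}N_k\bar\rho_{k-1}\log Q_k<\infty .
\]
Put $\epsilon_k=Q_k^{-N_k}$ and $\eta_k=104\,Q_k^{-1/4}$. Then $\epsilon_k\leq4^{-k}/C_*$, $\eta_k\leq1/2$, and $\sum\eta_k<\infty$.

\subsection{The induction}
A \emph{stage $k$} consists of:
\begin{itemize}
\item a diffeomorphism $h_k$ generated by a Hamiltonian with compact support in $U$;
\item an area preserving diffeomorphism $P_k$ with compact support in $\D_k$;
\item a union $A_k\subset\T$ of $\ell_k$ closed arcs $I$, of total length $\rho_k$, with an integer $\tau(I)\geq1$ for each arc.
\end{itemize}
We require the following.
\begin{enumerate}
\item[(a)] The arcs $I+ta$, over all arcs $I$ of $A_k$ and all integers $0\leq t\leq\tau(I)$, are pairwise disjoint.
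\item[(b)] $h_k=\id$ on $[I]_k$ and $h_k=\widehat P_k$ on $[I+\tau(I)a]_k$.
\item[(c)] $1/(4Q_k)\leq\rho_k\leq\bar\rho_k$ and $\ell_k\leq20\,Q_k^{3/2}\rho_k$.
\end{enumerate}
We write $\varphi_k=h_kRh_k^{-1}$ and $S_k=\rho_k\Lambda(P_k)$.

For stage $0$, let $A_0=I$ be a single arc of length $1/Q_0$, with $\tau(I)=1$. We may assume $1/Q_0<\|a\|$, so that (a) holds. Let $P_0$ be the time-one map of a radial function $K\in C_c^\infty(\D_0)$. Let $h_0$ be the time-one map of $\chi(\theta,y)K(z)$, where $\chi\in C_c^\infty(\T\times\B)$ vanishes near $I\times\B$ and equals $1$ near $(I+a)\times\{|y|\leq r_0\}$. Then (b) and (c) hold. Replacing a non-zero $K$ by large multiples of itself makes the shear of $P_0$ tend to infinity on an open set. So \emph{$S_0$ can be made as large as we like}, with no change in the parameters already chosen.

\begin{proposition}\label{P:step}
Given a stage $k-1$, there is a stage $k$ with the following properties.
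\begin{enumerate}
\item[(d)] $\varphi_k\varphi_{k-1}^{-1}$ is the time-one map of an autonomous Hamiltonian $H_k$, supported in $\{|y|\leq3/4,\ |z|\leq1/2\}$, with $\|H_k\|_{C^s}\leq C_sQ_k^{3s-N_k}$ for all $s$.
\item[(e)] $\|\theta\circ h_k^{-1}-\theta\circ h_{k-1}^{-1}\|\leq1/Q_k$ at every point of $U$.
\item[(f)] $S_k\geq(1-\eta_k)S_{k-1}-C_*N_k\bar\rho_{k-1}\log Q_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Abbreviate $Q=Q_k$, $\rho=\rho_{k-1}$ and $P=P_{k-1}$.

\textbf{Step 1: towers and runs.}
Let $Q^-<Q<Q^+$ be consecutive denominators of $a$. We use the classical partition of the circle into two towers. Each tower consists of closed arcs $F,F+a,F+2a,\dots$, called floors, and different floors have disjoint interiors. The first tower has $Q$ floors, of length $\|Q^-a\|\in(\frac1{2Q},\frac1Q)$. The second has $Q^-$ floors, of length $\|Qa\|\in(\frac1{2Q^+},\frac1{Q^+})$.

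If $Q$ is a jump we discard the second tower, whose total length is then less than $1/Q$. In either case, every remaining floor has length between $1/(2Q^2)$ and $1/Q$. The \emph{core} $F^\circ$ of a floor $F$ is the closed arc obtained by removing the fraction $1/Q$ of its length from each end.

Call a floor \emph{marked} if it is contained in $A_{k-1}$. Call it \emph{usable} if it is marked but is not the highest marked floor of its tower. At most $2\ell_{k-1}$ floors have an endpoint of $A_{k-1}$ in their interior. By (c) and $Q_{k-1}\leq\sqrt Q$, the usable floors therefore have total length at least
\[
\rho-\frac{2\ell_{k-1}+3}{Q}\geq\rho-\frac{5\ell_{k-1}}Q\geq(1-100\,Q^{-1/4})\rho .
\]
If $Q$ is a jump, let $m$ be the number of usable floors. Otherwise let $m=\lceil\rho\sqrt Q\,\rceil$. In each tower, group the usable floors in order of height into \emph{runs} of $m$ consecutive ones. In the first case there is one run and nothing is left over. In the second case the floors left over have total length at most $2(m-1)/Q\leq2\rho/\sqrt Q$.

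Let $A_k$ be the union of the cores of the lowest floors of the runs. The estimates above give
\begin{equation}\label{E:efficiency}
(1-\eta_k)\rho\leq m\rho_k\leq\rho .
\end{equation}
We check (c). If $Q$ is a jump, then $\ell_k=1$ and $1/(4Q)\leq\rho_k\leq1/Q$, as required. Otherwise, $\rho\sqrt Q\geq1/4$ implies $\rho\sqrt Q\leq m\leq5\rho\sqrt Q$. By \eqref{E:efficiency}, $\frac1{10}Q^{-1/2}\leq\rho_k\leq Q^{-1/2}$. There are at most $2Q$ floors, so $\ell_k\leq2Q\leq20\,Q^{3/2}\rho_k$.

\textbf{Step 2: the new conjugacy.}
Apply lemma \ref{L:average} to $P$, $m$ and $\epsilon_k$. Let $P_k$ be the product that appears there. It has compact support in $\D_k$, and (f) follows from the lemma and \eqref{E:efficiency}. The same functions $K_i$ are used for every run.

Consider one run, in a tower with base $F$. Label the heights of its floors $t_0<t_2<\dots<t_{2m-2}$. The floor $F+t_{2i}a$ lies in an arc $I$ of $A_{k-1}$, and we put $t_{2i+1}=t_{2i}+\tau(I)$. By (a), $t_{2i+1}$ is less than the height of the next marked floor, which exists by the definition of usable. Hence
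\[
t_0<t_1<\dots<t_{2m-1}
\]
are heights in the tower, and the intervals $[t_0,t_{2m-1}]$ of different runs in one tower are disjoint. Let $Y_i=\id$ for even $i$ and $Y_i=\widehat P$ for odd $i$. By (b),
\begin{equation}\label{E:frames}
h_{k-1}=Y_i\quad\text{on }[F+t_ia]_{k-1}.
\end{equation}

Choose a cut-off function $\chi(\theta,y)$ with compact support in $\operatorname{int}F\times\{|y|<r_{k-1}\}$, equal to $1$ near $F^\circ\times\{|y|\leq r_k\}$. The margins have width at least $1/(2Q^3)$, so we can arrange $\|\chi\|_{C^s}\leq C_sQ^{3s}$. For $1\leq i<m$ let $\Psi_i$ be the time-one map of $\chi K_i$. It has compact support in the interior of $[F]_{k-1}$, and it equals $\widehat\psi_i$ on $[F^\circ]_k$. Put
\[
\Psi_m=\id,\qquad\Psi_{2m-i}=\Psi_i^{-1}\quad(1\leq i<m),
\]
and let $\mu_i=Y_i^{-1}\Psi_iY_i$ for $1\leq i\leq2m-1$. Since $i$ and $2m-i$ have the same parity, $\mu_{2m-i}=\mu_i^{-1}$. Therefore
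\begin{equation}\label{E:cancel}
\mu_{2m-1}\cdots\mu_2\mu_1=\id .
\end{equation}
This identity holds everywhere, including the region where $\chi$ is not constant.

Define
\[
g=R^t\mu_i\cdots\mu_1R^{-t}\quad\text{on }[F+ta]_{k-1},\qquad t_i\leq t<t_{i+1},\quad1\leq i\leq2m-2 .
\]
Do this for every run, and let $g$ be the identity elsewhere. Then $g$ is a finite product of Hamiltonian diffeomorphisms with disjoint compact supports in $U$. Set $h_k=h_{k-1}g$. Since $g$ moves $\theta$ only within a floor, (e) holds.

To the arc $I=F^\circ+t_0a$ of $A_k$ assign $\tau(I)=t_m-t_0$. Cores of different floors are disjoint, so (a) holds. On $[I]_k$ both $g$ and $h_{k-1}$ are the identity. On $[F^\circ+t_ma]_k$, equation \eqref{E:frames} gives
\[
h_k=Y_m\,(Y_{m-1}^{-1}\widehat\psi_{m-1}Y_{m-1})\cdots(Y_1^{-1}\widehat\psi_1Y_1)=\widehat P_k ,
\]
because $Y_{i+1}Y_i^{-1}=\widehat P^{(-1)^i}$. This proves (b).

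\textbf{Step 3: the size of the perturbation.}
Compare $g$ on consecutive floors. The map $e=gRg^{-1}R^{-1}$ equals $R^{t_i}\mu_iR^{-t_i}$ on $[F+t_ia]_{k-1}$, for every run and $1\leq i\leq2m-1$, and it is the identity elsewhere. For $i=2m-1$ this uses \eqref{E:cancel}.

Now $\varphi_k\varphi_{k-1}^{-1}=h_{k-1}eh_{k-1}^{-1}$. By \eqref{E:frames}, conjugation by $h_{k-1}$ removes the factors $Y_i^{\pm1}$ from $\mu_i$. So $\varphi_k\varphi_{k-1}^{-1}$ is the product of the maps $R^{t_i}\Psi_iR^{-t_i}$. It is generated by a sum $H_k$ of translates of the functions $\pm\chi K_i$, with disjoint supports. Hence $\|H_k\|_{C^s}\leq C_sQ^{3s}\epsilon_k$, which is (d).
\end{proof}

\subsection{The limit}

\begin{proof}[Proof of theorem \ref{T:entropy}]
Apply proposition \ref{P:step} repeatedly. By (f),
\begin{equation}\label{E:S}
S_k\geq S_\infty:=S_0\prod_{j\geq1}(1-\eta_j)-C_*\Sigma\qquad\text{for all }k.
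\end{equation}
The product is positive, so the choice of $P_0$ makes $S_\infty$ as large as we wish.

\textbf{Step 1: convergence.}
The map $\varphi_0R^{-1}=h_0(Rh_0^{-1}R^{-1})$ is generated by a Hamiltonian with compact support in $U$. Run it during the time interval $[0,\frac12]$. For $k\geq1$, run $H_k$ during $[1-2^{-k},1-2^{-k-1}]$. In each case we reparameterize time by a rescaled bump function. By (d), $\|H_k\|_{C^s}=O(2^{-kN})$ for all $s$ and $N$. So the concatenation is a smooth Hamiltonian on $[0,1]\times M$, with compact support in $U$.

Let $\varphi$ be the composition of its time-one map with $R$. Then $\varphi_k\to\varphi$ in the $C^\infty$-topology. This gives the second and third assertions of the theorem.

\textbf{Step 2: periodic points.}
The set $U$ is invariant under $\varphi$, and $\varphi=R$ outside it. By (e), the maps $\theta_k=\theta\circ h_k^{-1}$ converge uniformly to a continuous map $\theta_\infty:U\to\T$. From $\theta_k\circ\varphi_k=\theta_k+a$ we obtain $\theta_\infty\circ\varphi=\theta_\infty+a$. As $a$ is irrational, $\varphi$ has no periodic point in $U$, and neither does $R$.

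\textbf{Step 3: entropy.}
Use a Riemannian metric which is Euclidean on $U$, and let $\Gamma$ be a common bound for all $\|D\varphi_k\|$. Fix an integer $T\geq1$ and put $f_k=\log\|D\varphi_k^T\|$. Volume preservation gives $f_k\geq0$ on $U$.

Let $I$ be an arc of $A_k$, and $\tau=\tau(I)$. By (b), $\varphi_k^\tau=\widehat P_kR^\tau$ on $[I]_k$. Cut the time interval $[0,\tau]$ at the times in one residue class modulo $T$, apply the chain rule, and average over the classes. For $x\in[I]_k$ with disk coordinate $z$, this gives
\[
\log\|DP_k(z)\|\leq\log\|D\varphi_k^\tau(x)\|\leq\frac1T\sum_{t=0}^{\tau}f_k(\varphi_k^t(x))+2T\log\Gamma .
\]
The sets $\varphi_k^t([I]_k)=h_k([I+ta]_k)$, over all $I$ and all $0\leq t\leq\tau(I)$, are pairwise disjoint by (a). Integrate the inequality over $\{\theta\in A_k,\ |y|\leq\frac12\}$. If $v$ denotes the volume of the ball $\{|y|\leq\frac12\}\subset\B$, we get
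\[
\frac1T\int_Uf_k\geq v\big(S_k-2\pi T\rho_k\log\Gamma\big).
\]
Let $k\to\infty$ with $T$ fixed. Since $\rho_k\to0$, \eqref{E:S} yields
\[
\frac1T\int_U\log\|D\varphi^T\|\geq vS_\infty\qquad\text{for every }T\geq1 .
\]
By the subadditive ergodic theorem, the integral over $U$ of the largest Lyapunov exponent of $\varphi$ is at least $vS_\infty$. Pesin's formula \cite{Pe} states that the metric entropy of a volume preserving $C^2$ diffeomorphism of a closed manifold is the mean of the sum of its positive exponents. So the metric entropy of $\varphi$ is at least $vS_\infty/\operatorname{vol}(M)$, where the volume form is $\omega^n/n!$. This can be made arbitrarily large.
\end{proof}

\appendix
\section{}

\subsection{An averaging inequality}\label{S:average}

\begin{proof}[Proof of lemma \ref{L:average}]
Choose $\zeta\in C_c^\infty(\D_k)$ equal to $1$ on the $2^{-k-3}$-neighborhood of $\D_{k-1}$, with $\|\zeta\|_{C^s}\leq C_s2^{ks}$. For $t\in\R$ and $b\in\C$ with $|t|,|b|\leq\epsilon$, let $\psi_{t,b}$ be the time-one map of
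\[
\zeta(z)\big(\tfrac t2|z|^2+\langle b,z\rangle\big).
\]
These functions satisfy the required bounds. If $C_*$ is large, then $\|D\psi_{t,b}^{-1}\|\leq2$, and every trajectory that ends in $\D_{k-1}$ at time one stays in the interior of $\{\zeta=1\}$. Thus on $\psi_{t,b}^{-1}(\D_{k-1})$ the map $\psi_{t,b}$ coincides with the rigid motion
\[
w_{t,b}(z)=e^{it}z+c(t)b,\qquad c(t)=i\int_0^1e^{ist}\,ds,\qquad\tfrac12\leq|c(t)|\leq1 .
\]

Let $Y$ be $P$ or $P^{-1}$. We have $\Lambda(Y)=\Lambda(P)$, since $P$ preserves area and $\|A^{-1}\|=\|A\|$ for $A\in\mathrm{SL}(2,\R)$. We claim that for every Borel unit vector field $\xi=e^{i\gamma}$ on $\D$ there is $(t,b)$ with
\begin{equation}\label{E:onestep}
\int_\D\log|D(Y\psi_{t,b})(z)\,\xi(z)|\,dz\geq\Lambda(P)-C_*\log\frac1\epsilon .
\end{equation}
Extend $Y$ to $\C$ by the identity, and let $e^{i\beta(w)}$ be a Borel choice of a unit vector most expanded by $DY(w)$. The integrand in \eqref{E:onestep} is at least
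\[
\log\|DY(\psi_{t,b}(z))\|-\log2+\log\big|\cos\big(t+\gamma(z)-\beta(w_{t,b}(z))\big)\big| .
\]
If $\psi_{t,b}(z)\in\D_{k-1}$, this follows from the formula for the rigid motion. Otherwise $DY=I$ at that point, and it follows from $\|D\psi_{t,b}^{-1}\|\leq2$.

The first term integrates to $\Lambda(P)$. For fixed $z$, we average the absolute value of the last term over $(t,b)$, substituting $w=w_{t,b}(z)$ for $b$. Since $|w-z|\leq2\epsilon$ and $db\leq4\,dw$, this average is at most
\[
\frac{4\cdot4\pi\epsilon^2}{2\epsilon\cdot\pi\epsilon^2}\ \sup_{s\in\R}\int_{-\epsilon}^{\epsilon}-\log|\cos(t+s)|\,dt=O\Big(\log\frac1\epsilon\Big),
\]
with an absolute implied constant. Fubini's theorem gives the claim.

Now let $W_1=P$, and let $\xi_0$ be a Borel field of unit vectors most expanded by $DP$. Given $W_i$, let $\xi_i$ be the normalized push-forward of $\xi_0$ by $W_i$. Choose $\psi_i$ by \eqref{E:onestep}, with $Y=P^{(-1)^i}$ and $\xi=\xi_i$, and put $W_{i+1}=P^{(-1)^i}\psi_iW_i$. The chain rule and area preservation give
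\[
\int_\D\log|DW_{i+1}\xi_0|\geq\int_\D\log|DW_i\xi_0|+\Lambda(P)-C_*\log\frac1\epsilon .
\]
The integral for $W_1$ equals $\Lambda(P)$, and the integral for $W_m$ is at most $\Lambda(W_m)$. Summing over $i$ proves the lemma.
\end{proof}

\subsection{Choosing the scales}\label{S:arith}

\begin{proof}[Proof of lemma \ref{L:nonBrjuno}]
Write $b(q)=\log(1/\|q\alpha\|)$. For each $j\geq0$ take the least $q\leq2^j$ that realizes $\Omega_\alpha(2^j)$, and let $\mathcal Q$ be the set of integers so obtained. It has at most one element in each interval $(2^{j-1},2^j]$, and $b$ is strictly increasing on it.

The series \eqref{E:Brjuno} is at most $2\sum_{q\in\mathcal Q}b(q)/q$, so the latter diverges. The elements with $b(q)<\sqrt q$ contribute at most $\sum_{q\in\mathcal Q}q^{-1/2}<\infty$ to $\sum b(q)/q$. Let $q_1<q_2<\cdots$ be the remaining elements. Then $b_k\geq\sqrt{q_k}$ and $\sum b_k/q_k=\infty$.

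Let $e_k\in\R^n$ be a shortest lift of $q_k\alpha$, in the supremum norm. The vector $q_{k+1}e_k-q_ke_{k+1}$ has integer entries. It is non-zero and has norm less than $2q_{k+1}|e_k|$, because $q_k|e_{k+1}|<q_{k+1}|e_k|$. Hence $q_{k+1}>e^{b_k}/2$. It follows that $q_k/q_{k+1}\leq2q_ke^{-\sqrt{q_k}}$, which is summable, and that $b_{k+1}\geq\sqrt{q_{k+1}}\geq3b_k$ for large $k$. Discarding finitely many terms finishes the proof.
\end{proof}

\begin{proof}[Proof of lemma \ref{L:Brjuno}]
Consider only the denominators of $a$ above a given large bound, and write $Q^+$ for the denominator following $Q$. Call a set of denominators \emph{separated} if $Q'\geq Q^2$ for all of its elements $Q<Q'$. The set of jumps is separated. Enlarge it to a maximal separated set $Q_0<Q_1<\cdots$, which is necessarily infinite.

Fix $k$, and let $Q'$ be the least denominator with $Q'\geq Q_k^2$. Then $Q'\leq Q_{k+1}$. If $Q'\neq Q_k^+$, the denominator preceding $Q'$ lies strictly between $Q_k$ and $Q_k^2$. It is therefore not a jump, and $Q'<Q_k^4$. In both cases $Q'\leq(Q_k^+)^4$. Maximality forces $Q_{k+1}<(Q')^2$, since otherwise $Q'$ could be added to the set. So $\log Q_{k+1}\leq8\log Q_k^+$, and
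\[
\bar\rho_k\log Q_{k+1}\leq
\begin{cases}8\,Q_k^{-1}\log Q_k^+&\text{if $Q_k$ is a jump,}\\ 16\,Q_k^{-1/2}\log Q_k&\text{otherwise.}\end{cases}
\]
Terms of the first kind are summable by the Brjuno condition. Terms of the second kind are summable because $Q_{k+1}\geq Q_k^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} D. V. Anosov and A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trudy Moskov. Mat. Ob\v{s}\v{c}. \textbf{23} (1970), 3--36.

\bibitem{AB} A. Avila and J. Bochi, \emph{A formula with some applications to the theory of Lyapunov exponents}, Israel J. Math. \textbf{131} (2002), 125--137.

\bibitem{AFLXZ} A. Avila, B. Fayad, P. Le Calvez, D. Xu and Z. Zhang, \emph{On mixing diffeomorphisms of the disc}, Invent. Math. \textbf{220} (2020), 673--714.

\bibitem{BXY} A. Blumenthal, J. Xue and L.-S. Young, \emph{Lyapunov exponents for random perturbations of some area-preserving maps including the standard map}, Ann. of Math. \textbf{185} (2017), 285--310.

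\bibitem{Br} B. Bramham, \emph{Pseudo-rotations with sufficiently Liouvillean rotation number are $C^0$-rigid}, Invent. Math. \textbf{199} (2015), 561--580.

\bibitem{Brj} A. D. Brjuno, \emph{Analytical form of differential equations}, Trans. Moscow Math. Soc. \textbf{25} (1971), 131--288.

\bibitem{Ci} E. \c{C}ineli, \emph{A generalized pseudo-rotation with positive topological entropy}, arXiv:2310.14761.

\bibitem{CGG} E. \c{C}ineli, V. L. Ginzburg and B. Z. G\"urel, \emph{On the growth of the Floer barcode}, arXiv:2207.03613.

\bibitem{CS} W. Craig and B. Simon, \emph{Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices}, Comm. Math. Phys. \textbf{90} (1983), 207--218.

\bibitem{Fl} A. Floer, \emph{Symplectic fixed points and holomorphic spheres}, Comm. Math. Phys. \textbf{120} (1989), 575--611.

\bibitem{GG09} V. L. Ginzburg and B. Z. G\"urel, \emph{Action and index spectra and periodic orbits in Hamiltonian dynamics}, Geom. Topol. \textbf{13} (2009), 2745--2805.

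\bibitem{GG18} V. L. Ginzburg and B. Z. G\"urel, \emph{Hamiltonian pseudo-rotations of projective spaces}, Invent. Math. \textbf{214} (2018), 1081--1130.

\bibitem{GS} V. Guillemin and S. Sternberg, \emph{Symplectic techniques in physics}, Cambridge University Press, 1984.

\bibitem{Ho} H. Hofer, \emph{Lusternik--Schnirelman-theory for Lagrangian intersections}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{5} (1988), 465--499.

\bibitem{JS} D. Joksimovi\'c and S. Seyfaddini, \emph{A H\"older-type inequality for the $C^0$ distance and Anosov--Katok pseudo-rotations}, arXiv:2207.11813.

\bibitem{Ka} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES \textbf{51} (1980), 137--173.

\bibitem{LS} F. Le Roux and S. Seyfaddini, \emph{The Anosov--Katok method and pseudo-rotations in symplectic dynamics}, J. Fixed Point Theory Appl. \textbf{24} (2022), Paper No. 36.

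\bibitem{LWY} Z. Liu, J. Wang and P. Yu, \emph{Non-rigid disk pseudo-rotations in $C^1$ and $C^{1,\beta}$}, arXiv:2610.09986.

\bibitem{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., AMS Colloquium Publications 52, 2012.

\bibitem{Pe} Ya. B. Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic theory}, Russian Math. Surveys \textbf{32} (1977), no. 4, 55--114.

\bibitem{Pi} S. Yu. Pilyugin, \emph{Inverse shadowing by continuous methods}, Discrete Contin. Dyn. Syst. \textbf{8} (2002), 29--38.

\bibitem{PSS} S. Piunikhin, D. Salamon and M. Schwarz, \emph{Symplectic Floer--Donaldson theory and quantum cohomology}, in Contact and symplectic geometry, Cambridge University Press, 1996, 171--200.

\bibitem{WYu} J. Wang and P. Yu, \emph{Rigidity and non-rigidity of disk pseudo-rotations below $C^2$}, arXiv:2611.25362.

\bibitem{WYou} Y. Wang and J. You, \emph{Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles}, Duke Math. J. \textbf{162} (2013), 2363--2412.

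\bibitem{Yo} L.-S. Young, \emph{Lyapunov exponents for some quasi-periodic cocycles}, Ergodic Theory Dynam. Systems \textbf{17} (1997), 483--504.

\end{thebibliography}

\end{document}
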